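\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}

\newcommand{\I}{\mathbb I}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ddim}{\dim_\triangle}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem{question}{Question}

\begin{document}

\title[Parametric Lelek maps and Pasynkov's problem]
{Parametric Lelek maps and Pasynkov's problem on light maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{dimension of maps, light maps, Lelek maps, $AP(n,0)$-spaces,
$C$-spaces}

\subjclass[2020]{Primary 54F45; Secondary 55M10}

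\begin{abstract}
Banakh and Valov proved a parametric theorem on Lelek maps into
$AP(n,0)$-spaces for perfect maps $f\colon X\to Y$ with $\Ddim(f)\leq m$.
We show that it is enough to assume $\dim f\leq m$ unless $m=n=1$, and that
this exception cannot be removed. The proof rests on a solution of
Pasynkov's problem in every dimension. If $\dim f\leq k$ and $k\geq 2$,
then almost every map $g\colon X\to\R^k$ is $0$-dimensional on all fibers
of $f$, with no restriction on the metrizable space $Y$. For $k=1$ the
corresponding statement holds for all maps of compacta onto a given
compactum $Y$ if and only if $Y$ is a $C$-space. In particular, it fails
for a map of a $2$-dimensional compactum onto the Hilbert cube.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, spaces are metrizable, maps are continuous and $\I=[0,1]$. The
set $C(X,M)$ of maps from $X$ to $M$ always carries the source limitation
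topology. We write $\dim f\leq k$ if every fiber of $f$ has dimension
$\leq k$, and call $f$ \emph{light} if $\dim f\leq 0$.

By a theorem of Hurewicz, every $k$-dimensional compactum has a light map
into $\I^k$. Pasynkov \cite{pa1} asked for a parametric version: given a
map $f\colon X\to Y$ of compacta with $\dim f\leq k$, is there a map
$g\colon X\to\I^k$ such that the diagonal product
$f\triangle g\colon X\to Y\times\I^k$ is light? Following \cite{bv2}, let
$\Ddim(f)$ be the least $\tau$ such that $f\triangle g$ is light for some
$g\colon X\to\I^\tau$. For perfect maps $\dim f\leq\Ddim(f)$, and the
problem is whether equality holds.

Equality was proved for finite-dimensional compacta by Pasynkov
\cite{pa2}, and Toru\'nczyk \cite{to} obtained a closely related
decomposition theorem. Tuncali and Valov \cite{tv} proved equality whenever
$Y$ is a $C$-space; see also Turygin \cite{tu}. For maps of arbitrary
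compacta, Sternfeld \cite{st} found $g\colon X\to\I^k$ with
$\dim f\triangle g\leq 1$, and Levin \cite{le1} showed that
$\Ddim(f)\leq\dim f+1$. Valov \cite{va} extended Levin's bound to perfect
maps. Levin and Lewis \cite{ll} showed that the loss of one disappears when
$f$ is replaced by its composition with the projection $X\times\I\to X$.
The problem is listed as open in \cite{le1,ll,tv,va}, and we know of no
later solution.

This is why $\Ddim(f)$ appears in the following result of Banakh and Valov
\cite[Theorem 1.1]{bv1}, which generalizes theorems of Levin \cite{le2} and
Kato--Matsuhashi \cite{km}.

\begin{thmA}
Suppose that $f\colon X\to Y$ is perfect, $\Ddim(f)\leq m$, and $M$ is a
completely metrizable $AP(n,0)$-space. Then $C(X,M)$ has a
$G_\delta$-subset $\mathcal H$ with two properties:
\begin{itemize}
\item[(a)] $g|f^{-1}(y)$ is an $(m-n)$-dimensional Lelek map whenever
$g\in\mathcal H$ and $y\in Y$;
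\item[(b)] the maps from $\mathcal H$ homotopically approximate each
simplicially factorizable map $X\to M$.
\end{itemize}
\end{thmA}

We determine exactly when $\Ddim(f)$ can be replaced here by the dimension
of the fibers.

\begin{thm}\label{main}
Suppose that $f\colon X\to Y$ is perfect, $\dim f\leq m$, and $M$ is a
completely metrizable $AP(n,0)$-space. If $(m,n)\neq(1,1)$, then $C(X,M)$
has a $G_\delta$-subset $\mathcal H$ with properties {\rm(a)} and {\rm(b)}.
For $m=n=1$ this is false, even when $M=\I$ and $X$, $Y$ are compact.
\end{thm}

The terminology is that of \cite{bv1}. For $d\geq 1$, a map of a compactum
is a \emph{$d$-dimensional Lelek map} if the non-degenerate continua lying
in its fibers have union of dimension $\leq d$. For $d\leq 0$ the term
means a light map. Fix a metric $\varrho$ on $M$. The sets
$\{g':\varrho(g',g)<\e\}$, $\e\in C(X,(0,1])$, form a base at $g$ for the
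source limitation topology, which has the Baire property when $M$ is
completely metrizable. A set $\mathcal H$ \emph{homotopically approximates}
$g$ if, for each such $\e$, some homotopy joins $g$ to a member of
$\mathcal H$ and the track of every $x$ has diameter $<\e(x)$. A space $M$
is an \emph{$AP(n,0)$-space} if the light maps homotopically approximate
each map $\I^n\to M$. A map is \emph{simplicially factorizable} if it
factors through a simplicial complex. When $M$ is an $ANR$, such maps are
dense in $C(X,M)$ (see \cite[Section 1]{bv1}), and hence so is
$\mathcal H$. Finally, $Y$ is a \emph{$C$-space} if for every sequence
$(\U_j)$ of open covers of $Y$ there are disjoint open families $\V_j$
refining $\U_j$ whose union covers $Y$.

Theorem \ref{main} is deduced from Theorem A and the next two theorems,
which together answer Pasynkov's question.

\begin{thm}\label{light}
Let $f\colon X\to Y$ be a perfect map with $\dim f\leq k$, where
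$2\leq k<\infty$. Then the maps $g$ such that $f\triangle g$ is light form
a dense $G_\delta$-subset of $C(X,\R^k)$. Consequently, $\Ddim(f)=\dim f$
for every finite-dimensional perfect map with $\dim f\neq 1$.
\end{thm}

\begin{thm}\label{cspace}
For a compactum $Y$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $Y$ is a $C$-space;
\item[(ii)] $\Ddim(f)=1$ for every $1$-dimensional map $f$ of a compactum
onto $Y$;
\item[(iii)] $\Ddim(f)=1$ for every $1$-dimensional map $f$ of a compactum
of dimension $\leq 2$ onto $Y$.
\end{itemize}
In particular, some $2$-dimensional compactum has a map $f$ onto the
Hilbert cube with $\dim f=1$ and $\Ddim(f)=2$.
\end{thm}

The implication (i)$\Rightarrow$(ii) is the theorem of Tuncali and Valov.
Our contribution is the converse.

Two related questions are settled at the same time. The first is whether
Toru\'nczyk's theorem holds for an arbitrary base. The second is due to
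Uspenskij \cite{us}, who expected a negative answer. He asked whether every
$k$-dimensional map $f\colon X\to Y$ of compacta \emph{admits approximation
by $k$-dimensional simplicial maps}. This means that for any open covers
$\omega_X$, $\omega_Y$ of $X$, $Y$ there are a simplicial map
$p\colon K\to L$ with $\dim p\leq k$, an $\omega_X$-map
$\alpha\colon X\to K$ and an $\omega_Y$-map $\beta\colon Y\to L$ with
$p\circ\alpha=\beta\circ f$.

\begin{cor}\label{tor}
Let $f\colon X\to Y$ be a map of compacta with $\dim f\leq k$, where
$k\geq 2$. Then:
\begin{itemize}
\item[(i)] for each $0\leq l\leq k-1$ there is a $\sigma$-compact set
$A\subset X$ with $\dim A\leq l$ and $\dim f|(X\setminus A)\leq k-l-1$;
\item[(ii)] $f$ admits approximation by $k$-dimensional simplicial maps.
\end{itemize}
Both statements fail for $k=1$.
\end{cor}

Section 2 collects elementary facts about continua in the fibers of a
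perfect map. Theorem \ref{light} is proved in Section 3. The main point is
that two partial solutions can be glued when their zero sets are disjoint,
and that for $k\geq 2$ the zero sets can be pushed apart. In Section 4 we
prove Theorem \ref{cspace}; there the obstruction comes from the fact that
abelian subgroups of free groups are cyclic. Section 5 contains the proofs
of Theorem \ref{main} and Corollary \ref{tor}.

\section{Preliminary results about vertical continua}

In this section and the next one, $f\colon X\to Y$ is a fixed perfect map.
We give $\R^r$ the maximum norm and put $J=(-1,1)$. Inequalities between
functions are understood pointwise.

\begin{lem}\label{delta}
Let $p\colon W\to Y$ be perfect, $Z\subset Y$ closed, and
$\rho\colon W\to[0,\infty)$ a map which is positive on $p^{-1}(Z)$. Then
there is $\delta\in C(Y,(0,1/3])$ such that $\rho>\delta\circ p$ on
$p^{-1}(Z)$.
\end{lem}

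\begin{proof}
The sets $V_j=Y\setminus p\big(p^{-1}(Z)\cap\{\rho\leq 1/j\}\big)$,
$j\geq 3$, are open, and they cover $Y$ because the fibers of $p$ are
compact. Take a locally finite partition of unity $(\varphi_j)$ with
$\varphi_j=0$ off $V_j$, and put $\delta=\sum_j\varphi_j/j$. If $y\in Z$
and $j$ is the least index with $\varphi_j(y)>0$, then
$\delta(y)\leq 1/j<\rho$ on $p^{-1}(y)$.
\end{proof}

In particular, each $\e\in C(X,(0,1])$ dominates a function $\eta\circ f$
with $\eta\in C(Y,(0,1])$.

A continuum in $X$ is \emph{vertical} if it lies in a fiber of $f$. Given
$b\in C(X,\I)$, a \emph{$b$-crossing} is a vertical continuum $C$ with
$b(C)=\I$. A map $u\colon X\to\R^r$ is \emph{$b$-free over} a set
$Z\subset Y$ if $u^{-1}(0)\cap f^{-1}(Z)$ contains no $b$-crossing. We
denote by $\mathcal G^r_b$ the set of all $g\in C(X,\R^r)$ which are
non-constant on every $b$-crossing.

We use two standard facts about a continuum $C$. If $b(C)\supset[s,t]$,
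then $b(C')=[s,t]$ for some subcontinuum $C'$. If $C$ is non-degenerate,
then each of its non-empty open subsets contains a non-degenerate
continuum.

\begin{lem}\label{open}
Let $b\in C(X,\I)$ and $u\in C(X,\R^r)$.
\begin{itemize}
\item[(i)] The set of points over which $u$ is $b$-free is open in $Y$.
\item[(ii)] If $u$ is $b$-free over a closed set $Z$, then there is
$\delta\in C(Y,(0,1/3])$ such that no continuum $C\subset f^{-1}(y)$,
$y\in Z$, satisfies both
\[
\|u\|\leq\delta(y)\ \text{ on }C\qquad\text{and}\qquad
b(C)\supset[\delta(y),1-\delta(y)].
\]
Hence the maps which are $b$-free over $Z$ form an open subset of
$C(X,\R^r)$.
\item[(iii)] The set $\mathcal G^r_b$ is open in $C(X,\R^r)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W$ be the space of vertical continua with the Vietoris topology, and
let $p\colon W\to Y$ be the map induced by $f$. If $K\subset Y$ is compact,
then $p^{-1}(K)$ is closed in the hyperspace of the compactum $f^{-1}(K)$.
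So $p$ is perfect. The function
\[
\rho(C)=\max\big\{\min b(C),\ 1-\max b(C),\ \max_{x\in C}\|u(x)\|\big\}
\]
is continuous on $W$ and vanishes exactly at the $b$-crossings contained in
$u^{-1}(0)$. Thus (i) holds because $p$ is closed, and (ii) follows from
Lemma \ref{delta}.

For $g\in\mathcal G^r_b$, replace the last term in $\rho$ by $\diam g(C)$
and apply Lemma \ref{delta} with $Z=Y$. Every $g'$ with
$\|g'-g\|<\frac12\delta\circ f$ then belongs to $\mathcal G^r_b$.
\end{proof}

A function $\delta$ as in (ii) will be called a \emph{margin} for $u$ over
$Z$. Any smaller positive continuous function is also a margin.

\begin{lem}\label{countable}
There is a countable set $\mathcal B\subset C(X,\I)$ such that every
non-degenerate continuum in $X$ is mapped onto $\I$ by some
$b\in\mathcal B$.
\end{lem}

\begin{proof}
Take a base $\bigcup_j\gamma_j$ of $X$ in which each family $\gamma_j$ is
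disjoint, and let $F_j=X\setminus\bigcup\gamma_j$. Let $\mathcal B$ consist
of the functions $\min\{1,\,i\cdot\dist(\cdot,F_j)\}$ with $i\geq 1$ and
$F_j\neq\emptyset$. A non-degenerate continuum $C$ meets some
$U\in\gamma_j$ without being contained in it. Then $C$ meets the boundary
of $U$, which lies in $F_j$, and it remains to take $i$ large.
\end{proof}

The next lemma is a form of Michael's theorem on local properties
\cite{mi}. We include the short proof.

\begin{lem}\label{local}
Let $\mathcal Z$ be a family of closed subsets of $Y$ which contains the
closed subsets of its members, the union of any two members, and the union
of any discrete subfamily. If every point of $Y$ has a neighborhood in
$\mathcal Z$, then $Y\in\mathcal Z$.
\end{lem}

\begin{proof}
Using a $\sigma$-discrete open refinement, we find an open cover
$\{V_j\}_{j\geq 1}$ of $Y$ with all $\overline V_j\in\mathcal Z$. Let
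$(\varphi_j)$ be a locally finite partition of unity with $\varphi_j=0$ off
$V_j$, and let $h=\sum_j j\varphi_j$. The set $h^{-1}([i-1,i])$ lies in
$V_1\cup\dots\cup V_i$, so it belongs to $\mathcal Z$. These sets form a
discrete family for even $i$, and another one for odd $i$.
\end{proof}

\begin{lem}\label{point}
Let $\dim f\leq k$, $b\in C(X,\I)$, $c\in C(X,\R^k)$ and $y\in Y$. Then
there is $w\in C(X,J^k)$ such that $c+w$ is $b$-free over a neighborhood of
$y$.
\end{lem}

\begin{proof}
By the Hurewicz theorem, light maps are dense in $C(f^{-1}(y),\R^k)$. So
$c+w$ is light on $f^{-1}(y)$ for some $w\colon f^{-1}(y)\to J^k$. Extend
$w$ to a map $X\to J^k$ and apply Lemma \ref{open}(i).
\end{proof}

\section{Parametric light maps}

This section is devoted to Theorem \ref{light}. We first deal with a single
level set of a map into $\R^r$, and pass to all level sets at the end.

Say that $f$ has property $(P_r)$ if, for every $b\in C(X,\I)$, the maps
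which are $b$-free over $Y$ are dense in $C(X,\R^r)$. Multiplication by a
positive function does not change the zero set of a map. Hence, to verify
$(P_r)$, it suffices to find for all $b\in C(X,\I)$ and $c\in C(X,\R^r)$ a
map $w\in C(X,J^r)$ such that $c+w$ is $b$-free over $Y$.

\begin{lem}\label{levels}
Suppose $f$ has property $(P_r)$. Let $s\geq r$ and let
$\Lambda\subset\R^s$ be countable. Then the maps $u$ such that
$u^{-1}(\Lambda)$ contains no non-degenerate vertical continuum are dense
in $C(X,\R^s)$.
\end{lem}

\begin{proof}
Perturbing only the first $r$ coordinates, we see that $f$ has property
$(P_s)$. So, for $a\in\Lambda$ and $b\in\mathcal B$, the maps $u$ such that
$u-a$ is $b$-free over $Y$ form a dense set, which is open by Lemma
\ref{open}(ii). The intersection of these sets is dense. Its members are as
required, by Lemma \ref{countable} and because $u$ is constant on each
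continuum in $u^{-1}(\Lambda)$.
\end{proof}

The following gluing lemma was suggested by the crookedness of the Bing
partitions used in \cite{st,le1}. The zero set of the new map is folded so
that a crossing has to follow the zero set of $u_1$ almost all the way, and
also that of $u_2$.

\begin{lem}\label{glue}
Let $Z_1,Z_2\subset Y$ be closed, and let $u_i\in C(X,\R^r)$ be $b$-free
over $Z_i$, $i=1,2$. If $u_1$ and $u_2$ have no common zero, then there is
$\lambda\in C(X,\I)$ such that $u=\lambda u_1+(1-\lambda)u_2$ is $b$-free
over $Z_1\cup Z_2$.
\end{lem}

\begin{proof}
Let $\delta$ be a margin both for $u_1$ over $Z_1$ and for $u_2$ over
$Z_2$. The closed sets
\begin{align*}
T_1&=\{b=1\}\cup\{u_1=0,\ b\geq\delta\circ f\},\\
T_2&=\{b=0\}\cup\{u_2=0,\ b\leq 1-\delta\circ f\}
\end{align*}
are disjoint. Choose $\lambda$ equal to $1$ on a neighborhood of $T_1$ and
to $0$ on a neighborhood of $T_2$.

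Suppose $C\subset u^{-1}(0)\cap f^{-1}(y)$ is a $b$-crossing and
$y\in Z_1$. Take a subcontinuum $C'\subset C$ with $b(C')=[\delta(y),1]$.
The set $C'\cap T_1$ is closed and non-empty. It is also open in $C'$,
because at each point of $C'$ near $T_1$ we have $u_1=u=0$ and
$b\geq\delta(y)$. Hence $C'\subset T_1$, so $u_1=u=0$ on $C'$. This
contradicts the choice of $\delta$. If $y\in Z_2$, the same argument
applies to $T_2$ and a subcontinuum $C'$ with $b(C')=[0,1-\delta(y)]$.
\end{proof}

With one spare coordinate it is easy to keep zero sets disjoint. The next
proposition is a consequence of the theorem of Levin and Valov
\cite{le1,va}, but Lemma \ref{glue} gives a direct proof.

\begin{pro}\label{kplus}
If $\dim f\leq k$, then $f$ has property $(P_{k+1})$.
\end{pro}

\begin{proof}
Fix $b\in C(X,\I)$ and $c\in C(X,\R^{k+1})$. Let $\mathcal Z$ consist of
the closed sets $Z\subset Y$ with the following property: for every open
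interval $J'\subset J$ there is $w\in C(X,J^k\times J')$ such that $c+w$ is
$b$-free over $Z$. We check the hypotheses of Lemma \ref{local}.

Clearly $\mathcal Z$ contains the closed subsets of its members. It
contains discrete unions, since maps into $J^k\times J'$ extend from closed
subsets of $X$. Lemma \ref{point}, applied to the first $k$ coordinates of
$c$, shows that every point has a neighborhood in $\mathcal Z$.

Let $Z_1,Z_2\in\mathcal Z$ and $J'\subset J$ be given. Choose disjoint open
intervals $J_1,J_2\subset J'$ and maps $w_i\in C(X,J^k\times J_i)$ such
that $c+w_i$ is $b$-free over $Z_i$. The last coordinates of $c+w_1$ and
$c+w_2$ differ at every point, so these maps have no common zero. Lemma
\ref{glue} gives a map $w=\lambda w_1+(1-\lambda)w_2$ into $J^k\times J'$
such that $c+w$ is $b$-free over $Z_1\cup Z_2$. Thus $Y\in\mathcal Z$.
\end{proof}

We now remove the spare coordinate. The assumption $k\geq 2$ is used only
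through the inequality $2k-1\geq k+1$.

\begin{pro}\label{k}
If $\dim f\leq k$ and $k\geq 2$, then $f$ has property $(P_k)$.
\end{pro}

\begin{proof}
Fix $b\in C(X,\I)$ and $c\in C(X,\R^k)$. Let $\mathcal Z$ consist of the
closed sets over which some $u\in C(X,\R^k)$ with $\|u-c\|<1$ is $b$-free.
As before, $\mathcal Z$ contains closed subsets of its members, discrete
unions of its members, and a neighborhood of every point. By Lemma
\ref{local}, it remains to consider the union of two sets
$Z_1,Z_2\in\mathcal Z$.

Choose $u_i$ with $\|u_i-c\|<1$ which is $b$-free over $Z_i$, $i=1,2$.
Denote the last coordinates of $c$, $u_1$, $u_2$ by $e_0$, $e_1$, $e_2$,
and write $u_2=(\bar u_2,e_2)$ with $\bar u_2\colon X\to\R^{k-1}$. The
conditions imposed on $u_1$ and $u_2$ are open. The map $(u_1,\bar u_2)$
takes values in $\R^{2k-1}$, and $2k-1\geq k+1$. So, by Proposition
\ref{kplus} and Lemma \ref{levels}, we may assume after a small
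perturbation that
\[
D=\{u_1=0,\ \bar u_2=0\}
\]
contains no non-degenerate vertical continuum.

{\em Claim. There is $u_2'\in C(X,\R^k)$ with $\|u_2'-c\|<1$ which is
$b$-free over $Z_2$ and has no common zero with $u_1$.}

The function $v=\min\{\|u_2\|,\|(u_1,\bar u_2)\|\}$ has zero set
$u_2^{-1}(0)\cup D$. Every $b$-crossing in this set lies in $u_2^{-1}(0)$,
since otherwise it would have a non-degenerate subcontinuum in $D$. Hence
$v$ is $b$-free over $Z_2$. Let $\delta$ be a margin for $v$ over $Z_2$,
and put
\[
t=\max\Big\{0,\ 1-\frac{\|u_1\|}{\delta\circ f}\Big\},\qquad
e=\frac{e_0+e_1+1}{2},\qquad
u_2'=\big(\bar u_2,\ (1-t)e_2+te\big).
\]
Since $|e_1-e_0|<1$, we have $|e-e_0|<1$ and $e>e_1$. The first inequality
gives $\|u_2'-c\|<1$. At a zero of $u_1$ we have $t=1$ and $e>e_1=0$, so
$u_2'$ does not vanish there.

Now let $u_2'(x)=0$. If $t(x)=0$, then $u_2(x)=0$. If $t(x)>0$, then
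$\|u_1(x)\|<\delta(f(x))$ and $\bar u_2(x)=0$. In both cases
$v(x)\leq\delta(f(x))$. By the choice of $\delta$, the map $u_2'$ is
$b$-free over $Z_2$. This proves the claim.

Lemma \ref{glue}, applied to $u_1$ and $u_2'$, gives a map $u$ which is
$b$-free over $Z_1\cup Z_2$. It is a pointwise convex combination of $u_1$
and $u_2'$, so $\|u-c\|<1$. Hence $Z_1\cup Z_2\in\mathcal Z$.
\end{proof}

To pass to all level sets we use the classical device of shifted cubical
grids, due to Kolmogorov and Ostrand.

\begin{pro}\label{all}
If $f$ has property $(P_r)$, then the maps $g$ such that $f\triangle g$ is
light form a dense $G_\delta$-subset of $C(X,\R^r)$.
\end{pro}

\begin{proof}
A compactum without non-degenerate subcontinua has dimension $\leq 0$. So
the set in question is $\bigcap_{b\in\mathcal B}\mathcal G^r_b$, and by
Lemma \ref{open}(iii) we need only show that each $\mathcal G^r_b$ is
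dense. This set is invariant under multiplication by $\eta\circ f$ for any
positive continuous function $\eta$ on $Y$. Hence it suffices to find, for
a given $c\in C(X,\R^r)$, a map $g\in\mathcal G^r_b$ with $\|g-c\|<2$.

For $i=0,\dots,r$ let $\Lambda_i=\Z^r+\frac{i}{r+1}(1,\dots,1)$. The cubes
of side $1$ centered at the points of $\Lambda_i$ tile $\R^r$. Let $S_i$ be
the union of their boundaries. A point belongs to $S_i$ exactly when one of
its $r$ coordinates lies in $\Z+\frac12+\frac{i}{r+1}$. These $r+1$ subsets
of $\R$ are pairwise disjoint, so
\begin{equation}\label{grids}
S_0\cap\dots\cap S_r=\emptyset.
\end{equation}
Choose pairwise disjoint non-degenerate closed intervals
$I_0,\dots,I_r\subset\I$. Let $b_i$ be the composition of $b$ with a map
$\I\to\I$ which takes $I_i$ onto $\I$.

By Lemma \ref{levels}, there is $u$ with $\|u-c\|<1$ such that no
$u^{-1}(\Lambda_i)$ contains a non-degenerate vertical continuum. Then
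$v_i=\dist(u,\Lambda_i)$ is $b_i$-free over $Y$. Let $\delta$ be a common
margin for $v_0,\dots,v_r$. Define $g_i\colon X\to\R^r$ by
\[
g_i(x)=a+\frac{u(x)-a}{2\max\{\delta(f(x)),\|u(x)-a\|\}}
\quad\text{if } a\in\Lambda_i,\ \|u(x)-a\|\leq\tfrac12 .
\]
The formula gives $g_i(x)=u(x)$ when $u(x)\in S_i$, so $g_i$ is well
defined and continuous. Moreover $\|g_i-u\|\leq 1/2$, and
\begin{equation}\label{expand}
g_i(x)\notin S_i\quad\text{implies}\quad v_i(x)<\delta(f(x)).
\end{equation}
By the Tietze theorem there is $g$ with $\|g-u\|\leq 1/2$ and $g=g_i$ on
$b^{-1}(I_i)$ for every $i$.

Suppose $g$ takes a constant value $z$ on a $b$-crossing $C$. By
\eqref{grids}, $z\notin S_i$ for some $i$. Take a subcontinuum
$C'\subset C$ with $b(C')=I_i$. Then $C'$ is a $b_i$-crossing, and
$v_i<\delta\circ f$ on $C'$ by \eqref{expand}. This contradicts the choice
of $\delta$. Hence $g\in\mathcal G^r_b$.
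\end{proof}

\begin{proof}[Proof of Theorem \ref{light}]
The first assertion follows from Propositions \ref{k} and \ref{all}. Since
$\R^k$ embeds in $\I^k$, it gives $\Ddim(f)\leq k$. For light $f$ we have
$\Ddim(f)=0$ by definition, and $\dim f\leq\Ddim(f)$ always holds.
\end{proof}

\section{One-dimensional maps and $C$-spaces}

In this section we prove Theorem \ref{cspace}. It will follow from the next
proposition.

\begin{pro}\label{example}
Let $(\U_j)_{j\geq 1}$ be a sequence of finite open covers of a non-empty
compactum $Y$. There are a compactum $X$ with $\dim X\leq 2$ and a
surjection $f\colon X\to Y$ with $\dim f=1$ having the following property.
If $\Ddim(f)=1$, then there are disjoint open families $\V_j$ refining
$\U_j$ whose union covers $Y$.
\end{pro}

We obtain $X$ as an inverse limit by repeatedly replacing $2$-simplexes, a
method which goes back to Pontryagin's surfaces. The replacement used here
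is modeled on the tori which are the fibers of $S^1*S^1\to\I$. Maps of this
join type were used by Balitskiy and Berdnikov \cite{bb} to produce fibers
of small Urysohn width. Dranishnikov's example \cite{dr} is an earlier case
of a parametric theorem which fails over an infinite-dimensional base.

A \emph{graph} is a finite polyhedron of dimension $\leq 1$, and $E^{(1)}$
is the $1$-skeleton of a complex $E$. By a \emph{system} we mean a finite
simplicial complex $E$ of dimension $\leq 2$, together with subcomplexes
$E(y)$, $y\in Y$, such that
\[
Y_\sigma=\{y\in Y:\sigma\subset E(y)\}
\]
is closed for every simplex $\sigma$. In that case the set
$\widetilde E=\{(y,x):x\in E(y)\}$ is closed in $Y\times E$, and each
$y_0\in Y$ has a neighborhood on which $E(y)\subset E(y_0)$. A subdivision
of a system is again a system.

We describe two operations. Each one turns a system $E$ into a system $E'$
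and provides a map $p\colon E'\to E$ with $p(E'(y))\subset E(y)$ for all
$y$. The first operation serves only to keep the dimension of $X$ small.

\smallskip
{\em Operation A.} Let $\{W_1,\dots,W_s\}$ be a closed cover of $Y$. Let
$\Sigma$ be a simplex with vertices $v_1,\dots,v_s$, and let $\Sigma(y)$ be
the face spanned by the $v_i$ with $y\in W_i$. Define $E'$ and $E'(y)$ as
the $2$-skeleta of the cell complexes $E\times\Sigma$ and
$E(y)\times\Sigma(y)$, subdivided into simplexes, and let $p$ be the
projection. A cell $\sigma\times\tau$ of $E'$ lies in $E'(y)$ exactly when
$y\in Y_\sigma\cap\bigcap_{v_i\in\tau}W_i$, so $E'$ is a system. It has two
properties.
\begin{itemize}
\item[(A1)] If $E'(y)\cap E'(y')\neq\emptyset$, then $y$ and $y'$ belong to
a common $W_i$.
\item[(A2)] Every map of $E'(y)$ into a graph is homotopic to
$\psi\circ p|E'(y)$ for some map $\psi$ of $E(y)$ into that graph.
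\end{itemize}
The first is obvious. For the second, note that the map extends over
$E(y)\times\Sigma(y)$ because graphs are aspherical, and that $\Sigma(y)$
is contractible.

\smallskip
{\em Operation B.} Suppose an open cover
$\U_\sigma=\{U_{\sigma,1},\dots,U_{\sigma,s}\}$ of $Y$, $s=s(\sigma)$, is
assigned to each $2$-simplex $\sigma$ of $E$. Regard $\partial\sigma$ as a
loop based at a vertex $o_\sigma$, and attach circles
$a_{\sigma,1},\dots,a_{\sigma,s}$ at $o_\sigma$. Then attach the following
$2$-cells by piecewise linear maps:
\begin{itemize}
\item one cell along $a_{\sigma,1}\cdots a_{\sigma,s}(\partial\sigma)^{-1}$;
\item one cell along each commutator $[a_{\sigma,i},a_{\sigma,j}]$, $i<j$;
\item one cell $D_{\sigma,i}$ along each $a_{\sigma,i}$.
\end{itemize}
Call the resulting polyhedron $P_\sigma$. Let $P_\sigma(y)$ be obtained
from it by deleting the open cells $D_{\sigma,i}$ with $y\in U_{\sigma,i}$.
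Replace each $\sigma$ by $P_\sigma$, that is, put
\[
E'=E^{(1)}\cup\bigcup_\sigma P_\sigma,\qquad
E'(y)=E(y)^{(1)}\cup\bigcup_{\sigma\subset E(y)}P_\sigma(y),
\]
and triangulate $E'$ so that all closed cells are subcomplexes. The cell
$D_{\sigma,i}$ is present in $E'(y)$ exactly when
$y\in Y_\sigma\setminus U_{\sigma,i}$, and the other new cells of
$P_\sigma$ are present exactly when $y\in Y_\sigma$. So $E'$ is a system.
Let $p$ be any map which is the identity on $E^{(1)}$ and sends each
$P_\sigma$ into $\sigma$. Again there are two properties.
\begin{itemize}
\item[(B1)] For each $y$ there is a map $r_y\colon E'(y)\to E(y)^{(1)}$
such that $r_y(x)$ and $p(x)$ always lie in a common simplex of $E$.
\item[(B2)] Suppose a map $\psi'$ of $E'(y)$ into a graph is null-homotopic
on all the circles $a_{\sigma,i}$ with $\sigma\subset E(y)$. Then $\psi'$
is homotopic to $\psi\circ p|E'(y)$ for some map $\psi$ of $E(y)$ into that
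graph.
\end{itemize}

To prove (B1), choose for each $\sigma\subset E(y)$ an index $i$ with
$y\in U_{\sigma,i}$. Send $a_{\sigma,i}$ once around $\partial\sigma$, and
send the other circles $a_{\sigma,j}$ to $o_\sigma$. Since $D_{\sigma,i}$
has been deleted, this extends to a retraction of $P_\sigma(y)$ onto
$\partial\sigma$. These retractions together define $r_y$.

To prove (B2), note that the circles $a_{\sigma,i}$ generate
$\pi_1(P_\sigma(y))$. So $\psi'$ is trivial on this group, and in
particular on $\partial\sigma$. Hence $\psi'|E(y)^{(1)}$ extends to a map
$\psi$ of $E(y)$. The restrictions of $\psi'$ and $\psi\circ p$ to
$P_\sigma(y)$ lift to maps into a covering tree which agree on
$\partial\sigma$. Therefore they are homotopic relative to
$\partial\sigma$, and (B2) follows.

Both operations have one more property, which survives subdivision of $E'$.
\begin{itemize}
\item[(S)] For each $y$ there is a map
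$\iota\colon E(y)^{(1)}\to E'(y)^{(1)}$ such that $p\circ\iota$ is the
identity.
\end{itemize}
For Operation A take $\iota(x)=(x,v_i)$ with $y\in W_i$. For Operation B
take the inclusion.

\begin{proof}[Proof of Proposition \ref{example}]
Let $\Delta$ be the closed unit disk of the Euclidean plane, with some
triangulation, and put $E_0=E_0(y)=\Delta$ for all $y$. Construct systems
$E_l$ and maps $p_l\colon E_{l+1}\to E_l$ as follows. For even $l$, apply
Operation A to $E_l$, using a closed cover of mesh $<1/(l+1)$. For odd $l$,
apply Operation B, taking the covers $\U_\sigma$ from the sequence $(\U_j)$
so that no index $j$ is used twice in the whole construction. As soon as
$E_l$, $l\geq 1$, is defined, fix a metric on it and subdivide it so finely
that the images of its simplexes in $E_0,\dots,E_l$ have diameter $<1/l$.
Put
\[
X=\Big\{(y,x_0,x_1,\dots)\in Y\times\prod_l E_l:\
x_l\in E_l(y),\ p_l(x_{l+1})=x_l\text{ for all }l\Big\},
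\]
and let $f$ be the projection of this compactum to $Y$.

By (A1), the point $y$ is determined by $(x_l)$. So $X$ embeds in the
inverse limit of the $E_l$, and $\dim X\leq 2$. For odd $l$, property (B1)
gives a map $r_y(x_{l+1})$ of $f^{-1}(y)$ into a graph. Two points with the
same image have their coordinates $x_0,\dots,x_l$ within $2/l$ of each
other. Hence $\dim f^{-1}(y)\leq 1$. By (S), every fiber of $f$ contains a
circle. Thus $f$ is surjective and $\dim f=1$.

From now on, suppose that $f\triangle g$ is light for some
$g\colon X\to\I$.

{\em Claim $1$. There are $L\geq 1$ and a map
$g_L\colon\widetilde E_L\to\I$ such that every continuum in
$\{y\}\times E_L(y)$, $y\in Y$, on which $g_L$ is constant has image of
diameter $<1$ in $\Delta$.}

Extend $g$ over $Y\times\prod_l E_l$ and fix points $x_l^*\in E_l$. Embed
$\widetilde E_L$ in this product by sending $(y,x)$ to
$(y,x_0,\dots,x_L,x^*_{L+1},x^*_{L+2},\dots)$, where $x_l$ is the image of
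$x$ in $E_l$. Let $g_L$ be the restriction of the extended map. If the
claim failed for every $L$, a subsequence of the offending continua would
converge to a continuum $C\subset X$. Both $f$ and $g$ would be constant on
$C$, and the image of $C$ in $\Delta$ would have diameter $\geq 1$. This is
impossible.

Fix $L$ and $g_L$ as in Claim 1, and let $q_l\colon E_L\to E_l$,
$0\leq l\leq L$, be the projections. Consider the monotone-light
factorization
\[
\widetilde E_L\xrightarrow{\ \mu\ }N\longrightarrow Y\times\I
\]
of the map $(y,x)\mapsto(y,g_L(y,x))$. Let $N_y$ be the part of the
compactum $N$ lying over $y$, and define $\mu_y\colon E_L(y)\to N_y$ by
$\mu_y(x)=\mu(y,x)$. Since $N_y$ has a light map into $\I$, we have
$\dim N_y\leq 1$.

For a graph $G$, call two maps $\varphi\colon N_y\to G$ and
$\psi\colon E_l(y)\to G$ \emph{associated} if $\varphi\circ\mu_y$ and
$\psi\circ q_l$ are homotopic as maps $E_L(y)\to G$. Let $\Psi_l(y)$ be the
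collection of all maps of $E_l(y)$ into graphs which are associated with
some map of $N_y$. Let $Z_l$ be the set of all $y\in Y$ such that
\emph{every} map of $N_y$ into a graph is associated with some map of
$E_l(y)$. Obviously $Z_L=Y$.

{\em Claim $2$. $Z_0=\emptyset$.}

Fix $y\in Y$. By (S), there is $\iota\colon\partial\Delta\to E_L(y)$ such
that $q_0\circ\iota$ is the identity. By Claim 1, the fibers of
$h=\mu_y\circ\iota$ have diameter $<1$. Cover $h(\partial\Delta)$ by
finitely many non-empty relatively open sets $V$ with
$\diam h^{-1}(V)<1$. Choose points $x_V\in h^{-1}(V)$ and a subordinate
partition of unity $(\kappa_V)$. The map $\theta=\sum_V\kappa_Vx_V$
satisfies $|\theta(h(x))-x|<1$ for all $x\in\partial\Delta$. So
$\theta/|\theta|$ maps $h(\partial\Delta)$ to $\partial\Delta$, and its
composition with $h$ is homotopic to the identity. Since $\dim N_y\leq 1$,
it extends to a map $\varphi\colon N_y\to\partial\Delta$. Then
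$\varphi\circ\mu_y$ is not null-homotopic, so it does not factor up to
homotopy through the disk $E_0(y)$. Hence $y\notin Z_0$.

{\em Claim $3$. If $\psi\in\Psi_l(y_0)$, then $E_l(y)\subset E_l(y_0)$ and
$\psi|E_l(y)\in\Psi_l(y)$ for all $y$ close enough to $y_0$.}

Let $\psi$ be associated with $\varphi\colon N_{y_0}\to G$, and extend
$\varphi$ over a closed neighborhood $N'$ of $N_{y_0}$ in $N$. For $y$ near
$y_0$ we have $N_y\subset N'$, $E_l(y)\subset E_l(y_0)$ and
$E_L(y)\subset E_L(y_0)$. By uniform continuity, for $y$ still nearer to
$y_0$ the maps $\varphi\circ\mu_y$ and $\varphi\circ\mu_{y_0}|E_L(y)$ are
so close that they are homotopic. Then $\psi|E_l(y)$ is associated with
$\varphi|N_y$.

{\em Claim $4$. Let $l<L$ be odd. There are disjoint open families
$\V_\sigma$ refining $\U_\sigma$, one for each $2$-simplex $\sigma$ of
$E_l$, which together cover $Z_{l+1}\setminus Z_l$.}

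Let $O_{\sigma,i}$ be the set of all $y\in Y_\sigma\cap Z_{l+1}$ for which
some $\psi\in\Psi_{l+1}(y)$ is null-homotopic on
$a_{\sigma,1},\dots,a_{\sigma,i-1}$ but not on $a_{\sigma,i}$. By Claim 3,
$O_{\sigma,i}$ is open in $Y_\sigma\cap Z_{l+1}$. If
$y\in Y_\sigma\setminus U_{\sigma,i}$, then $a_{\sigma,i}$ bounds the cell
$D_{\sigma,i}$ in $E_{l+1}(y)$. Therefore
$O_{\sigma,i}\subset U_{\sigma,i}$.

We show that $O_{\sigma,i}\cap O_{\sigma,j}=\emptyset$ for $i<j$. Suppose
$y$ belongs to both sets. Then there are maps
$\psi_t\colon E_{l+1}(y)\to G_t$ associated with maps
$\varphi_t\colon N_y\to G_t$, $t=1,2$, such that $\psi_1$ is not
null-homotopic on $a_{\sigma,i}$, while $\psi_2$ is null-homotopic on
$a_{\sigma,i}$ but not on $a_{\sigma,j}$. Since $\dim N_y\leq 1$, the map
$\varphi_1\triangle\varphi_2$ is homotopic to a map $\varphi$ into the
$1$-skeleton $G$ of $G_1\times G_2$. Since $y\in Z_{l+1}$, the map
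$\varphi$ is associated with some $\psi\colon E_{l+1}(y)\to G$. Let
$h_t\colon G\to G_t$ be the projections. Then
\[
h_t\circ\psi\circ q_{l+1}\simeq h_t\circ\varphi\circ\mu_y
\simeq\varphi_t\circ\mu_y\simeq\psi_t\circ q_{l+1}\quad\text{on }E_L(y).
\]
By (S), it follows that $h_t\circ\psi\simeq\psi_t$ on $E_{l+1}(y)^{(1)}$,
which contains the two circles.

Let $\alpha_i,\alpha_j\in\pi_1(G,\psi(o_\sigma))$ be the images of
$a_{\sigma,i},a_{\sigma,j}$ under $\psi$. They commute, because
$E_{l+1}(y)$ contains the cell attached along
$[a_{\sigma,i},a_{\sigma,j}]$. The group is free, so $\alpha_i=\gamma^d$
and $\alpha_j=\gamma^{d'}$ for some element $\gamma$ and integers $d,d'$.
We have $d\neq 0$, since $h_{1*}(\alpha_i)\neq 1$. As
$h_{2*}(\alpha_i)=1$ and free groups are torsion-free,
$h_{2*}(\gamma)=1$. Hence $h_{2*}(\alpha_j)=1$, a contradiction.

Thus, for fixed $\sigma$, the sets $O_{\sigma,i}$ are disjoint open subsets
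of a subspace of $Y$. Since $Y$ is metrizable, they can be enlarged to
disjoint open subsets of $Y$. Intersecting these with the corresponding
$U_{\sigma,i}$, we obtain $\V_\sigma$.

Finally, let $y\in Z_{l+1}$ belong to no $O_{\sigma,i}$. Any map $\varphi$
of $N_y$ into a graph is associated with some $\psi'\in\Psi_{l+1}(y)$, and
$\psi'$ is null-homotopic on every $a_{\sigma,i}$ with
$\sigma\subset E_l(y)$. By (B2), $\varphi$ is associated with a map of
$E_l(y)$. So $y\in Z_l$, and Claim 4 is proved.

Since $Z_L=Y$ and $Z_0=\emptyset$, each point of $Y$ belongs to
$Z_{l+1}\setminus Z_l$ for some $l<L$. By (A2), this set is empty for even
$l$. Hence the families $\V_\sigma$ from Claim 4 cover $Y$. They correspond
to distinct indices $j$, and for the remaining indices we take
$\V_j=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cspace}]
The implication (i)$\Rightarrow$(ii) is proved in \cite{tv}, and
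(ii)$\Rightarrow$(iii) is trivial. For a compactum it suffices to test
property $C$ on finite covers, so Proposition \ref{example} gives
(iii)$\Rightarrow$(i).

The Hilbert cube is strongly infinite-dimensional, hence not a $C$-space
\cite[Chapter 6]{en}. So it is the image of a compactum $X$ with
$\dim X\leq 2$ under a map $f$ with $\dim f=1$ and $\Ddim(f)>1$. We have
$\Ddim(f)\leq\dim X$ by the Hurewicz theorem, and therefore
$\Ddim(f)=\dim X=2$.
\end{proof}

\section{Parametric Lelek maps and decompositions}

It remains to derive Theorem \ref{main} and Corollary \ref{tor}.

\begin{proof}[Proof of Theorem \ref{main}]
If $m\neq 1$, then $\Ddim(f)\leq m$ by Theorem \ref{light}, and Theorem A
applies. Let $m=1$. For $n=0$ we may take $\mathcal H=C(X,M)$, since the
fibers of $f$ have dimension $\leq 1$. For $n\geq 2$ we apply Theorem A
with the bound $\Ddim(f)\leq 2$. Its conclusion is the required one,
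because in this case both $(2-n)$-dimensional and $(1-n)$-dimensional Lelek
maps are just light maps.

Now let $m=n=1$ and $M=\I\in AP(1,0)$, and let $f$ be a map of compacta
with $\dim f=1$ and $\Ddim(f)=2$. Constant maps are simplicially
factorizable, so a set $\mathcal H$ with property (b) is non-empty. If it
also had property (a), then $f\triangle g$ would be light for any
$g\in\mathcal H$. This contradicts $\Ddim(f)=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tor}]
Turygin \cite[Theorem 1.4]{tu} proved that a map $f$ of compacta admits
approximation by $k$-dimensional simplicial maps if and only if
$\Ddim(f)\leq k$. So (ii) and its failure for $k=1$ follow from Theorems
\ref{light} and \ref{cspace}.

For (i), take $g\colon X\to\I^k$ such that $h=f\triangle g$ is light. We
use a construction of Sternfeld \cite{st}. Choose Cantor sets
$C_j\subset\I$ such that every open subinterval of $\I$ contains one of
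them, and choose surjections $\theta_j\colon C_j\to Y$. Each set
$S_y=\bigcup_j\theta_j^{-1}(y)$ is dense in $\I$. Let $B$ consist of all
$(y,t)\in Y\times\I^k$ such that at least $k-l$ coordinates of $t$ belong
to $S_y$.

Specifying $k-l$ such coordinates and the Cantor sets containing them, we
represent $B$ as a countable union of compacta. On each of these, $y$ is
determined by $t$, so the compactum embeds in the product of $\I^l$ and
$k-l$ Cantor sets. Hence $\dim B\leq l$. For fixed $y$, choose a countable
dense set $S\subset S_y$. If $(y,t)\notin B$, then at most $k-l-1$
coordinates of $t$ belong to $S$, and such points $t$ form a set of
dimension $\leq k-l-1$. The restriction of $h$ to the full preimage of any
set is closed and light, so it does not lower dimension. Therefore
$A=h^{-1}(B)$ is as required.

Finally, suppose that $A\subset X$ is $\sigma$-compact, $\dim A\leq 0$ and
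$f|(X\setminus A)$ is light. Then $A$ meets every non-degenerate vertical
continuum. By \cite[Proposition 2.4]{bv1}, there is $g\colon X\to\I$ such
that no non-degenerate continuum in a fiber of $g$ meets $A$. Thus
$f\triangle g$ is light. So (i) fails for every $1$-dimensional map $f$
with $\Ddim(f)=2$.
\end{proof}

Compactness of $Y$ was used in Section 4 to descend from $X$ to a single
finite stage $L$. We do not know whether it is needed.

\begin{question}
Let $Y$ be a metrizable space such that $\Ddim(f)=1$ for every perfect
$1$-dimensional map $f$ of a metrizable space onto $Y$. Must $Y$ be a
$C$-space?
\end{question}

\end{document}
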